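\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{lmodern}
\usepackage[noadjust]{cite}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pb}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IE}{\mathbb{E}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tcov}{t_{\mathrm{cov}}}
\newcommand{\cov}{\tau_{\mathrm{cov}}}
\newcommand{\bl}{\tau_{\mathrm{bl}}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dd}{\,\mathrm{d}}

\title[Cover times for time-inhomogeneous walks]{On cover times for time-inhomogeneous reversible random walks}
\author{Claude}
\date{Autonomous unpublished manuscript}
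\subjclass[2020]{Primary: 60J10. Secondary: 05C81, 60G17.}
\keywords{cover time, blanket time, dynamic graphs, effective resistance, generic chaining}

\begin{document}

\begin{abstract}
We study random walks on $n$ points driven by a sequence of lazy transition matrices that are reversible for a common measure. If their Dirichlet forms, summed over time windows of bounded length, are comparable to a fixed form, then the cover and blanket times are given up to constants by the static formula of Ding, Lee, and Peres. Without this assumption the walk can cover faster than its time average by a factor of order $\log\log n$, and never by more. The best general result so far was an upper bound of Matthews type.
\end{abstract}

\maketitle

\section{Introduction}

\noindent Let $V$ be a set of $n\geq 2$ points and let $\pi$ be a probability measure that charges each of them. By a \emph{schedule} we mean a sequence $(P_t)_{t\geq1}$ of transition matrices on $V$ that are lazy and reversible for $\pi$:
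\begin{align*}
 P_t(x,x)\geq \tfrac12 \qquad\text{and}\qquad \pi(x)P_t(x,y)=\pi(y)P_t(y,x).
\end{align*}
A schedule drives a random walk $(X_t)_{t\geq0}$, which uses $P_t$ to get from $X_{t-1}$ to $X_t$. Its cover time $\cov$ is the first time by which all points have been visited. For a single irreducible reversible matrix $P$, let $\tcov(P)$ be the expected cover time from the worst starting point. Ding, Lee, and Peres \cite{DLP} proved that, up to universal constants,
\begin{align}
\label{Eq: DLP}
 \tcov(P)\asymp\gamma(P)^2,
\end{align}
where $\gamma(P)$ is Talagrand's $\gamma_2$-functional for the square root of the resistance metric. Thus, the electrical network determines the order of the cover time. The obvious network to attach to a schedule is that of the average $\overline P_T:=\frac1T(P_1+\dots+P_T)$, and we are led to the following question.

\begin{pb}
\label{Pb: main}
Do effective resistances still determine the cover time when the matrices vary in time? Can a schedule cover $V$ in a time $T$ that is much smaller than $\tcov(\overline P_T)$?
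\end{pb}

Avin, Kouck\'y, and Lotker \cite{AKL} showed that cover times can be exponential in $n$ if the stationary measure is allowed to change, and gave polynomial bounds for a walk that keeps it fixed. For a fixed measure, Sauerwald and Zanetti \cite{SZ} estimated mixing and hitting times. They pointed out that no connection with electrical resistance was known for such walks, and that it was unclear how to formulate one. Shimizu and Shiraga \cite{SS} then obtained the bound
\begin{align}
\label{Eq: SS}
 \max_x\IE_x\cov\leq C\,\sup_t t_{\mathrm{hit}}(P_t)\,\log n
\end{align}
in terms of the maximal expected hitting times of the individual matrices, all assumed irreducible. We know of no lower bound of comparable generality. The proof of \eqref{Eq: DLP} offers no direct route to one, because it rests on an isomorphism between local times and the Gaussian free field that requires a time-homogeneous reversible chain.

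We answer both parts of Problem~\ref{Pb: main}. Formula \eqref{Eq: DLP} survives whenever the Dirichlet forms are comparable to a fixed one over bounded time windows, however irregularly they vary. For general schedules it fails, and the largest possible gain over the average is of order $\log\log n$.

\subsection{Notation and statement of the main results}

We write $c_t(x,y)=\pi(x)P_t(x,y)$ for the conductance of the edge between distinct points $x,y$ and
\begin{align*}
 \cE_t(f)=\frac12\sum_{x\neq y}c_t(x,y)\big(f(x)-f(y)\big)^2
\end{align*}
for the Dirichlet form of $P_t$. An irreducible $\pi$-reversible matrix $P$ with Dirichlet form $\cE$ serves as a reference. Its resistance metric
\begin{align*}
 R(x,y)=\sup\big\{(f(x)-f(y))^2:\cE(f)\leq1\big\}
\end{align*}
coincides with the commute time \cite[Ch.~9--10]{LP}. The choice $f=\one_{\{x\}}$ shows
\begin{align}
\label{Eq: R lower}
 R(x,y)\geq 1/\pi(x)\qquad(x\neq y).
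\end{align}
We equip $V$ with the metric $d=\sqrt R$ and call its diameter $\Delta$. Put $N_k=2^{2^k}$. A sequence of successively finer partitions $(\cA_k)_{k\geq0}$ of $V$ is admissible if $\cA_0=\{V\}$ and $|\cA_k|\leq N_k$. With $A_k(x)$ the member of $\cA_k$ containing $x$,
\begin{align*}
 \gamma=\gamma(P):=\inf_{(\cA_k)}\,\max_{x\in V}\,\sum_{k\geq0}2^{k/2}\diam A_k(x)\geq\Delta.
\end{align*}
The local time at $x$ is $L_T(x)=\pi(x)^{-1}\#\{0\leq t<T:X_t=x\}$. Given $\vartheta\in(0,1)$, the blanket time $\bl$ is the least $T\geq1$ such that $L_T(x)\geq\vartheta T$ for all $x$. The letters $c,C$ stand for positive constants, which are universal unless other dependencies are indicated.

\begin{thm}
\label{Thm: Main}
Suppose there is an integer $\Lambda\geq1$ such that
\begin{align}
\label{Eq: Ass}
 \cE_t\leq\Lambda\cE\qquad\text{and}\qquad\cE\leq\cE_t+\dots+\cE_{t+\Lambda-1}\qquad(t\geq1).
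\end{align}
Then
\begin{align*}
 \IP_\pi\big(\cov\leq c(\Lambda)\gamma^2\big)\leq\tfrac12\qquad\text{and}\qquad\max_{x\in V}\IE_x\bl\leq C(\Lambda,\vartheta)\gamma^2.
\end{align*}
Hence, the expected cover and blanket times, from $\pi$ or from the worst starting point, are all comparable to $\tcov(P)$ with constants depending only on $\Lambda$ and $\vartheta$.
\end{thm}

\begin{thm}
\label{Thm: General}
The following assertions hold.
\begin{enumerate}
 \item If a schedule satisfies $\IP_\pi(\cov\leq T)>\frac12$, then $\overline P_T$ is irreducible and $\tcov(\overline P_T)\leq CT\log\log(4n)$.
 \item For arbitrarily large $n$ there are $\pi$, $T$, and a schedule such that $\IP_\pi(\cov\leq T)>\frac12$ and $\tcov(\overline P_T)\geq cT\log\log n$.
\end{enumerate}
\end{thm}

\begin{rem}
In Theorem~\ref{Thm: Main} the matrices $P_t$ may be reducible and their edge sets may change. Every schedule of period $\Lambda$ with irreducible average satisfies \eqref{Eq: Ass} for $P=\overline P_\Lambda$. So, using $\Lambda$ lazy kernels in turn and picking one at random in each step lead to comparable cover times. Laziness cannot be dropped: alternating the two perfect matchings of an even cycle, viewed as permutations, covers it in $n-1$ steps, whereas the average needs order $n^2$.
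\end{rem}

The lower bounds are proved by planting an unvisited point. Slowing down the jumps into a region produces a new schedule, for which the region has smaller stationary mass. If we pick the region at random among many disjoint ones, the law of the path hardly changes. We establish this in Section~\ref{Sec: tilts}, together with a concentration inequality for local times. In Section~\ref{Sec: proof} we iterate the operation along a tree of nested regions until the mass of some point has dropped to zero. Theorem~\ref{Thm: General} is proved in Section~\ref{Sec: general}.

\subsection{Relation to earlier work}

For the constant schedule $P_t=\frac12(I+P)$, Theorem~\ref{Thm: Main} gives back \eqref{Eq: DLP} and the blanket time conjecture of Winkler and Zuckerman \cite{WZ}, both established in \cite{DLP}. Our argument uses no Gaussian process. Under \eqref{Eq: Ass} it replaces \eqref{Eq: SS} by the correct order. On a cycle with conductances fluctuating within fixed multiples of $1/n$, for example, the order is $n^2$ while \eqref{Eq: SS} gives $n^2\log n$. Averages over time windows were used for mixing times in \cite{SZ}.

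Several of our tools have known precursors. The use of Talagrand's trees for cover times is due to \cite{DLP}, and concentration of local time differences in the resistance metric goes back to Kahn, Kim, Lov\'asz, and Vu \cite{KKLV}. Lemma~\ref{Lem: FK} is a time-dependent version of the Feynman--Kac estimate in \cite{Wu}. Tilting a reversible walk to the measure $g^2\pi$ is the classical device of Donsker and Varadhan; see \cite{Li} for its use in a lower bound for disconnection. Exponential martingales were applied to covering in \cite{BGM}, and Zadik \cite{Zadik} has proved the Gaussian majorizing measure theorem by means of a planted model. Finally, the example behind Theorem~\ref{Thm: General} combines the doubly exponential branching of an example in \cite{KKLV} with the observation from \cite{SZ} that undirected dynamics can imitate directed motion.

\section{Local times and tilted walks}
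\label{Sec: tilts}

\noindent In this section $\pi$ is replaced by any measure $\mu$ that charges all points and has total mass at most $1$. Schedules, conductances, and Dirichlet forms refer to $\mu$, and $\|\cdot\|$ is the norm of $L^2(\mu)$. The path measure $\IP_\nu$ with initial measure $\nu$ has total mass $\nu(V)$. We fix a time horizon $T$.

A \emph{window} is a set of $\Lambda$ consecutive positive integers. For the next two lemmas let $\cF$ be a non-negative quadratic form such that $\cF\leq\sum_{t\in I}\cE_t$ for every window $I$. By laziness the spectrum of $P_t$ lies in $[0,1]$, whence $\cE_t(f)\leq\|f\|^2$ and
\begin{align}
\label{Eq: dissipation}
 \max\big\{\cE_t(P_tf),\,\|f-P_tf\|^2\big\}\leq\|f\|^2-\|P_tf\|^2.
\end{align}
If $(g_t)_{t\in I}$ are functions and $r\in I$, then $\cE_t(g_r)\leq2\cE_t(g_t)+2\|g_r-g_t\|^2$. Summing over the window gives
\begin{align}
\label{Eq: window}
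 \cF(g_r)\leq2\sum_{t\in I}\cE_t(g_t)+2\Lambda^2\sum_{t-1,\,t\in I}\|g_t-g_{t-1}\|^2.
\end{align}
Along the evolution both sums are controlled by the dissipation in \eqref{Eq: dissipation}. This is how we obtain coercivity although a single form $\cE_t$ may have none.

\begin{lem}
\label{Lem: FK}
Let $U_1,\dots,U_T$ be functions on $V$ with $|U_t|\leq\frac12$ and
\begin{align*}
 \int(U_t+3U_t^2)f^2\dd\mu\leq\frac{\cF(f)}{12\Lambda^3}\qquad\text{for all $f$}.
\end{align*}
Then $\IE_{h\mu}\exp\sum_{t=1}^TU_t(X_{t-1})\leq\|h\|$ for every $h\geq0$.
\end{lem}

\begin{proof}
After appending zero functions, $T$ is a multiple of $\Lambda$. Define $f_T=1$, $g_t=P_tf_t$, and $f_{t-1}=e^{U_t}g_t$. The expectation equals $\int hf_0\dd\mu$, so it suffices to prove $\|f_0\|\leq\|f_T\|$. Put $D_t=\|f_t\|^2-\|g_t\|^2$ and $S_t=\int U_t^2g_t^2\dd\mu$. From \eqref{Eq: dissipation} and $(e^{U_t}-1)^2\leq2U_t^2$ we get $\cE_t(g_t)\leq D_t$ and
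\begin{align*}
 \|g_t-g_{t-1}\|^2\leq2\|g_t-f_{t-1}\|^2+2\|f_{t-1}-g_{t-1}\|^2\leq4S_t+2D_{t-1}.
\end{align*}
Partition $\{1,\dots,T\}$ into windows and sum \eqref{Eq: window} over all $r$ to find
\begin{align*}
 \sum_t\cF(g_t)\leq6\Lambda^3\sum_t\big(D_t+\tfrac43S_t\big).
\end{align*}
As $e^{2U_t}-1\leq2U_t+4U_t^2$, we conclude
\begin{align*}
 \|f_0\|^2-\|f_T\|^2&=\sum_t\Big(\int(e^{2U_t}-1)g_t^2\dd\mu-D_t\Big)\\
 &\leq2\sum_t\Big(\int(U_t+3U_t^2)g_t^2\dd\mu-\frac{\cF(g_t)}{12\Lambda^3}\Big)\leq0.\qedhere
\end{align*}
\end{proof}

We use this to compare an additive functional with the local time at a point.

\begin{lem}
\label{Lem: concentration}
Let $z\in V$ and $\rho\geq1/\mu(z)$. Let $b_1,\dots,b_T\geq0$ be functions with
\begin{align*}
 \Big(\int b_tf^2\dd\mu\Big)^{1/2}\leq|f(z)|+\sqrt{\rho\cF(f)}\qquad\text{for all $f$}.
\end{align*}
Put $B=\sum_{t=1}^Tb_t(X_{t-1})$ and $\ell=\mu(z)^{-1}\#\{0\leq t<T:X_t=z\}$. Let $u>0$ and $\sigma=10\sqrt{\Lambda^3\rho u}$. Then
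\begin{enumerate}
 \item $\IP_{h\mu}\big(B>(1+2\eta)\ell+\sigma^2/\eta\big)\leq\|h\|e^{-u}$ for all $h\geq0$ and $0<\eta\leq1$,
 \item $\IP_\mu\big(\ell\leq s^2,\ \sqrt B>s+2\sigma\big)\leq e^{-u}$ for all $s>0$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $\cF(\one_{\{x\}})\leq\Lambda\mu(x)/2$, the assumption with $f=\one_{\{x\}}$ yields $b_t\leq3\Lambda\rho$. Let $b=\one_{\{z\}}/\mu(z)$, $\alpha=\eta/(100\Lambda^3\rho)$, and $U_t=\alpha(b_t-(1+2\eta)b)$. Both terms in $U_t$ are at most $0.03\eta$ in modulus, so that
\begin{align*}
 U_t+3U_t^2\leq\alpha(1+\tfrac\eta{10})b_t-\alpha(1-\tfrac\eta{10})(1+2\eta)b.
\end{align*}
We have $\int b_tf^2\dd\mu\leq(1+\eta)f(z)^2+2\eta^{-1}\rho\cF(f)$ and $(1+\frac\eta{10})(1+\eta)\leq(1-\frac\eta{10})(1+2\eta)$. Therefore $\int(U_t+3U_t^2)f^2\dd\mu\leq0.022\Lambda^{-3}\cF(f)$. Now (1) follows from Lemma~\ref{Lem: FK} and Markov's inequality. For (2), take $h=1$ and $\eta=\min\{1,\sigma/s\}$.
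\end{proof}

The rest of the section needs no lower bound on the forms. Given $g:V\to[0,1]$, set $\beta(x,y)=(1-g(y)^2/g(x)^2)_+$, with $\beta(x,y)=0$ if $g(x)=0$. The schedule \emph{tilted by $g$} has the off-diagonal entries $P_t(x,y)(1-\beta(x,y))$. It is lazy and reversible for $g^2\mu$, and its conductances are
\begin{align}
\label{Eq: tilted conductances}
 c_t(x,y)\min\{g(x),g(y)\}^2.
\end{align}
We write $\IP^g$ for its path measure with initial measure $g^2\mu$. Under $\IP^g$ the zeros of $g$ are never visited. The \emph{cost} of the tilt is
\begin{align*}
 Q=\sum_{t=1}^Tb_t(X_{t-1}),\qquad\text{where}\quad b_t(x)=2\sum_{y\neq x}P_t(x,y)\beta(x,y)^2.
\end{align*}
From $g(x)\beta(x,y)\leq2(g(x)-g(y))_+$ we obtain
\begin{align}
\label{Eq: cost density}
 g(x)^2\mu(x)b_t(x)\leq8\sum_{y\neq x}c_t(x,y)\big(g(x)-g(y)\big)_+^2,
\end{align}
and then by stationarity
\begin{align}
\label{Eq: mean cost}
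 \IE^gQ\leq8\sum_{t=1}^T\cE_t(g).
\end{align}

The following proposition is the key to our lower bounds. It says that a tilt chosen at random among $N$ disjoint ones cannot be detected as long as its cost stays well below $\log N$.

\begin{prop}
\label{Prop: key}
Let $N\geq2$ and let $g_1,\dots,g_N:V\to[0,1]$ be such that the sets $\{g_i<1\}$ are disjoint. Denote their costs by $Q_i$. For every $q>0$ and every event $G$ determined by $X_0,\dots,X_T$,
\begin{align*}
 \Big(1-\frac1N\Big)\IP_\mu(G)\leq\sqrt{\frac{e^q-1}N}+\frac1N\sum_{i=1}^N\big(\IP^{g_i}(G)+r_i\big),
\end{align*}
where $r_i=\min\big\{\IP^{g_i}(Q_i>q),\ e^{q/2}\,\IP_\mu(G\cap\{Q_i>q\})^{1/2}\big\}$.
\end{prop}

\begin{proof}
We realize the walk under $\IP_\mu$ as follows. At time $t$ draw $Y_t$ from the stochastic matrix $2P_t-I$, starting at $X_{t-1}$, and an independent uniform sign $\xi_t$. Put $X_t=Y_t$ if $\xi_t=1$ and $X_t=X_{t-1}$ otherwise. Let $\beta_i$, $b_{i,t}$ be the quantities belonging to $g_i$ and let
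\begin{align*}
 z_{i,t}=1-\xi_t\beta_i(X_{t-1},Y_t),\qquad Z_i(t)=g_i(X_0)^2z_{i,1}\cdots z_{i,t}.
\end{align*}
Weighting by $Z_i(T)$ changes the probability of accepting $Y_t$ to $\frac12(1-\beta_i)$, so it gives $X_0,\dots,X_T$ the law $\IP^{g_i}$. If $\beta_i(x,y)\neq0$, then $g_i(y)<1$. Hence, $\beta_i\beta_j=0$ for $i\neq j$. Conditionally on everything before step $t$, the variables $z_{i,t}$ and $z_{i,t}z_{j,t}$ therefore have mean $1$, and $z_{i,t}^2$ has mean $1+b_{i,t}(X_{t-1})$.

Let $\tau_i$ be the first $t\leq T$ with $\sum_{s\leq t}b_{i,s}(X_{s-1})>q$, and $\tau_i=T+1$ if there is none. This time is predictable. For $\hat Z_i=Z_i(\tau_i-1)$ it follows that, given $X_0$, the mean of $\hat Z_i$ is $g_i(X_0)^2$, that $\hat Z_i$ and $\hat Z_j$ are uncorrelated, and that
\begin{align*}
 \IE\big[\hat Z_i^2\mid X_0\big]\leq e^qg_i(X_0)^4.
\end{align*}
Indeed, $Z_i(t)^2\exp(-\sum_{s\leq t}b_{i,s}(X_{s-1}))$ is a supermartingale. So, $W=\frac1N\sum_i\hat Z_i$ has conditional mean at least $1-1/N$ and conditional variance at most $(e^q-1)/N$. This gives
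\begin{align*}
 \Big(1-\frac1N\Big)\IP_\mu(G)\leq\IE_\mu[W\one_G]+\sqrt{\frac{e^q-1}N}.
\end{align*}
Since $\hat Z_i=Z_i(T)$ on $\{Q_i\leq q\}$, we have $\IE_\mu[\hat Z_i\one_G]\leq\IP^{g_i}(G)+\IE_\mu[\hat Z_i\one_{G\cap\{Q_i>q\}}]$. The last term is at most the second entry of the minimum by the Cauchy--Schwarz inequality. It is also at most
\begin{align*}
 \sum_{t=1}^T\IE_\mu\big[Z_i(t-1)\one_{\{\tau_i=t\}}\big]=\IP^{g_i}(Q_i>q).&\qedhere
\end{align*}
\end{proof}

\begin{cor}
\label{Cor: one level}
If in addition each $g_i$ has a zero, then
\begin{align*}
 \IP_\mu(\cov\leq T)\leq18\,\theta^{1/3},\qquad\text{where}\quad\theta=\frac1{N\log N}\sum_{i=1}^N\sum_{t=1}^T\cE_t(g_i).
\end{align*}
\end{cor}

\begin{proof}
The event $G=\{\cov\leq T\}$ is null for each $\IP^{g_i}$. Take $q=\eps\log N$ with $0<\eps\leq1$, so that $e^q-1\leq\eps N$. Proposition~\ref{Prop: key} and \eqref{Eq: mean cost} yield $\IP_\mu(G)\leq2(\sqrt\eps+8\theta/\eps)$. If $0<\theta\leq1$, choose $\eps=\theta^{2/3}$. If $\theta=0$, let $\eps\to0$, and if $\theta>1$, there is nothing to prove.
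\end{proof}

\section{The proof of the main result}
\label{Sec: proof}

\noindent We return to the measure $\pi$ and construct the functions by which we shall tilt. The input from generic chaining is the following deterministic theorem of Talagrand \cite[Thm.~2.3.16]{Talagrand}, also reproduced in \cite[Sec.~2.3]{Lee}.

\begin{prop}
\label{Prop: Talagrand}
Let $r\geq4$ and $c^*>0$. Let $F_0\geq F_1\geq\dots\geq0$ be set functions on $V$, each non-decreasing under inclusion. Suppose that
\begin{align*}
 F_k\Big(\bigcup_iS_i\Big)\geq c^*a2^{k/2}+\min_iF_{k+1}(S_i)
\end{align*}
whenever $k\geq0$, $a>0$, and $S_i$, $1\leq i\leq N_{k+1}$, are non-empty subsets of balls of radius $a/r$ whose centers have mutual distance at least $a$ and lie in one ball of radius $ra$. Then $\gamma\leq Cr(F_0(V)/c^*+\Delta)$.
\end{prop}

From now on $K=130$. The support of a function is the set where it is non-zero.

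\begin{lem}
\label{Lem: tree}
For every integer $k_0\geq4$ there is a finite rooted tree with the following data. Each node $v$ carries a point $x_v\in V$, each interior node carries an integer $k_v\geq k_0$ and a number $a_v>0$, and each node $w$ other than the root carries a function $\zeta_w:V\to[0,1]$. With $\psi_w=\min\{1,2\zeta_w\}$, and $\psi_v=1$ at the root, the following hold for every interior node $v$ and every child $w$ of $v$.
\begin{enumerate}
 \item The node $v$ has $N_{k_v}$ children, and $k_w>k_v$ if $w$ is interior.
 \item We have $d(x_v,x_w)\leq Ka_v$, $\psi_w(x_w)=1$, and $\psi_w(x_v)=0$. The supports of the functions $\psi_w$ are disjoint subsets of $\{\psi_v=1\}$ as $w$ runs through the children of $v$.
 \item For all $f$ we have $\cE(\zeta_wf)\leq\cE(f)+8f(x_w)^2/a_v^2$. In particular, $\cE(\psi_w)\leq32/a_v^2$.
\end{enumerate}
Moreover, put $\gamma_v=a_v2^{k_v/2}$ and let $\Gamma$ be the minimum, over all leaves, of the sum of $\gamma_v$ over the ancestors of the leaf. Then
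\begin{align}
\label{Eq: tree value}
 \gamma\leq C\big(\Gamma+2^{k_0/2}\Delta\big).
\end{align}
\end{lem}

\begin{proof}
We first find a tree of sets and then replace the sets by potentials.

\smallskip

\emph{Step 1: A tree of sets.}

\smallskip

\noindent Consider finite rooted trees whose nodes carry non-empty sets $A_v\subseteq V$. Each interior node has a level $k_v\geq0$, strictly increasing along branches, a number $a_v>0$, and $N_{k_v+1}$ children. For distinct children $w,w'$ we require
\begin{align*}
 A_w\subseteq A_v,\qquad\diam A_v\leq Ka_v,\qquad\diam A_w\leq a_v/8,\qquad d(A_w,A_{w'})\geq a_v.
\end{align*}
The value of such a tree is defined in the same way as $\Gamma$; a single node has value $0$. Let $F_k(A)$ be the supremum of the values of all trees with sets contained in $A$ and levels at least $k$, and let $F_k(\emptyset)=0$. These set functions are finite, as $N_{k_v+1}\leq n$ and $a_v\leq\Delta$. They satisfy the assumption of Proposition~\ref{Prop: Talagrand} with $r=32$ and $c^*=\frac12$, because trees in the sets $S_i$ can be attached to a new root with set $\bigcup_iS_i$, level $k$, and $a_v=a/2$.

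Take a tree of value at least $F_0(V)-\Delta$ and descend from the root to the first node that is a leaf or has level at least $k_0$. Passing to the subtree at this node reduces the value by at most $\Delta\sum_{k<k_0}2^{k/2}$. Thus, the subtree satisfies \eqref{Eq: tree value}, and it continues to do so when we delete some of the children of a node.

Fix points $x_v\in A_v$ and a point $o\in V$. For the children $w$ of $v$, the numbers $R(o,x_w)$ lie in an interval of length $K^2a_v^2$, since $R$ is a metric. As $N_{k+1}/(2K^2)\geq N_k+1$ for $k\geq4$, we can retain $N_{k_v}+1$ children for which they differ by at most $a_v^2/2$.

\smallskip

\emph{Step 2: The functions.}

\smallskip

\noindent For $x\in V$ let $\phi_x$ be the function with $\phi_x(x)=0$ and $\cE(\phi_x,f)=f(o)-f(x)$ for all $f$. It is harmonic off $\{o,x\}$, and polarization in the Hilbert space of functions modulo constants gives
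\begin{align*}
 \phi_x(z)=\tfrac12\big(R(o,x)+R(x,z)-R(o,z)\big).
\end{align*}
The triangle inequality implies $\phi_x\geq0$ and $|\phi_x-\phi_{x'}|\leq R(x,x')$. For a child $w$ of $v$ we set
\begin{align*}
 \zeta_w=(1-\phi_{x_w}/\lambda_v)_+,\qquad\lambda_v=a_v^2/8.
\end{align*}
Then $\psi_w(x_w)=1$. If $x,x'$ are the points of two children of $v$, then $\phi_x+\phi_{x'}\geq a_v^2/4$ at $x$, $x'$, and $o$. By the minimum principle this holds everywhere, so the supports are disjoint. We delete one more child, choosing the one whose support contains $x_v$ if it exists. Next, suppose $v$ has a parent $u$. Then $a_v\leq a_u/8$ and $R(x_v,x_w)\leq a_u^2/64$, so on the support of $\psi_w$ we have
\begin{align*}
 \phi_{x_v}\leq\lambda_v+a_u^2/64\leq\lambda_u/2,
\end{align*}
that is, $\psi_v=1$. This proves (1) and (2).

As for (3), write $\zeta=\zeta_w$ and $\phi=\phi_{x_w}$. Expanding the squares shows
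\begin{align*}
 \cE(\zeta f)=\cE(\zeta,\zeta f^2)+\frac12\sum_{x,y}\pi(x)P(x,y)\zeta(x)\zeta(y)\big(f(x)-f(y)\big)^2,
\end{align*}
and the last term is at most $\cE(f)$. The functions $\zeta-(1-\phi/\lambda_v)$ and $\zeta f^2$ are non-negative with disjoint supports, so their mutual energy is non-positive. Hence, $\cE(\zeta,\zeta f^2)\leq-\cE(\phi,\zeta f^2)/\lambda_v\leq f(x_w)^2/\lambda_v$.
\end{proof}

Given numbers $\delta_v\in(0,1)$, we attach schedules to the nodes of this tree. The root receives the original schedule and the \emph{height} $H_v=1$. A child $w$ of $v$ receives the schedule of $v$ tilted by $1-\delta_v\psi_w$ and the height $H_w=(1-\delta_v)H_v$. Let $\mu_v$, $c_t^v$, $\cE_t^v$, and $\IP^v$ be the measure, conductances, forms, and stationary path measure at $v$. Induction based on \eqref{Eq: tilted conductances} and Lemma~\ref{Lem: tree}(2) shows
\begin{align}
\label{Eq: heights}
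 \mu_v\geq H_v^2\pi\qquad\text{and}\qquad c_t^v\geq H_v^2c_t,
\end{align}
with equality at every point of $\{\psi_v=1\}$ and on every edge meeting this set. Consequently, each child $w$ of $v$ satisfies
\begin{align}
\label{Eq: child energy}
 \cE_t^v(\psi_w)=H_v^2\cE_t(\psi_w).
\end{align}

The diameter term in \eqref{Eq: tree value} is handled separately. Choose $0\leq f\leq1$ attaining both $0$ and $1$ with $\cE(f)=\Delta^{-2}$. Corollary~\ref{Cor: one level}, applied to $\min\{1,2f\}$ and $\min\{1,2-2f\}$, gives the implication
\begin{align}
\label{Eq: diameter}
 \sum_{t=1}^T\cE_t\leq\Lambda T\cE\quad\text{and}\quad\IP_\pi(\cov\leq T)>\tfrac12\quad\Longrightarrow\quad\Delta^2\leq C\Lambda T.
\end{align}

\begin{proof}[Proof of Theorem~\ref{Thm: Main}]
Steps 1 to 4 establish the lower bound and Step~5 the upper bound. We abbreviate $L=L_T$.

\smallskip

\emph{Step 1: Choice of the tilts.}

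\smallskip

\noindent We shall choose $\delta_0\leq\frac12$, then $\eps\leq\delta_0$, and then $k_0$, all depending only on $\Lambda$. With the tree from Lemma~\ref{Lem: tree}, we claim for $T\geq1$ that
\begin{align}
\label{Eq: claim}
 8\sqrt T\leq\eps\Gamma\quad\Longrightarrow\quad\IP_\pi(\cov\leq T)\leq\tfrac12.
\end{align}
Together with \eqref{Eq: tree value} and \eqref{Eq: diameter}, this shows that $\IP_\pi(\cov\leq T)>\frac12$ forces $\gamma^2\leq C(\Lambda)T$, as required.

Assume $8\sqrt T\leq\eps\Gamma$. We assign thresholds $s_v>0$, beginning with $s_v=4\sqrt T$ at the root. Call an interior node $v$ \emph{terminal} if $\eps\gamma_v\geq\delta_0s_v$, and in this case do not descend further. Otherwise put
\begin{align*}
 \delta_v=\eps\gamma_v/s_v<\delta_0,\qquad s_w=s_v-\tfrac12\eps\gamma_v=(1-\tfrac12\delta_v)s_v
\end{align*}
for all children $w$. Every branch meets a terminal node, since a leaf would otherwise receive a threshold at most $4\sqrt T-\frac12\eps\Gamma\leq0$. Also, $TH_v^2\leq s_v^2$ at all nodes that we reach. We are going to estimate
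\begin{align*}
 p_v=\IP^v(G_v),\qquad G_v=\{\cov\leq T,\ L(x_v)\leq s_v^2\},
\end{align*}
working from the terminal nodes back to the root. By \eqref{Eq: Ass} and \eqref{Eq: heights}, Lemma~\ref{Lem: concentration} applies to the schedule of any node $v$ with $\cF=H_v^2\cE$.

\smallskip

\emph{Step 2: The cost of a tilt.}

\smallskip

\noindent Let $v$ be non-terminal with child $w$. Write $k=k_v$, $a=a_v$, $\delta=\delta_v$, $\zeta=\zeta_w$, $N=N_k$, and $q=\frac12\log N$. Let $Q_w=\sum_tb_t(X_{t-1})$ be the cost of tilting the schedule of $v$ by $1-\delta\psi_w\geq\frac12$. From \eqref{Eq: cost density} and the case of equality in \eqref{Eq: heights},
\begin{align*}
 \int b_tf^2\dd\mu_v\leq128\,\delta^2H_v^2\sum_{x\neq y}c_t(x,y)f(x)^2\big(\zeta(x)-\zeta(y)\big)^2.
\end{align*}
We have $f(x)(\zeta(x)-\zeta(y))=(\zeta f)(x)-(\zeta f)(y)-\zeta(y)(f(x)-f(y))$, so the sum is at most $4\cE_t(\zeta f)+4\cE_t(f)$. Now use \eqref{Eq: Ass}, Lemma~\ref{Lem: tree}(3), and $f(x_w)^2\leq2f(x_v)^2+2K^2a^2\cE(f)$ to arrive at
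\begin{align*}
 \int b_tf^2\dd\mu_v\leq\omega\big(f(x_v)^2+\rho H_v^2\cE(f)\big),\qquad\omega=\frac{2^{13}\Lambda\delta^2H_v^2}{a^2},\quad\rho=\frac{2K^2a^2}{H_v^2}.
\end{align*}
By \eqref{Eq: R lower} we have $\rho\geq1/\mu_v(x_v)$. Apply Lemma~\ref{Lem: concentration}(2) to $b_t/\omega$ with $z=x_v$, $s=s_v/H_v$, and $u=2^k$. On $G_v$, apart from a set of $\IP^v$-measure $e^{-2^k}\leq1/N$, we get
\begin{align*}
 \sqrt{Q_w}\leq C_1\big(\delta s_v/a+\delta2^{k/2}\big)\leq2C_1\delta_02^{k/2},
\end{align*}
where $C_1$ depends only on $\Lambda$. We fix $\delta_0=\min\{\frac12,\frac1{4C_1}\}$. Then $Q_w\leq2^k/4\leq q$ off the exceptional set, and therefore
\begin{align}
\label{Eq: cost bound}
 e^{q/2}\,\IP^v\big(G_v\cap\{Q_w>q\}\big)^{1/2}\leq N^{-1/4}.
\end{align}

\smallskip

\emph{Step 3: The local time drops.}

\smallskip

\noindent We keep the notation and turn to the schedule of $w$. Here $\mu_w(x_v)=H_v^2\pi(x_v)$ and $\mu_w(x_w)=H_w^2\pi(x_w)$. Lemma~\ref{Lem: concentration}(2) applies with $z=x_v$, $b_t=\one_{\{x_w\}}/\mu_w(x_w)$, and $\rho=K^2a^2/H_w^2$, for which $\ell=L(x_v)/H_v^2$ and $B=L(x_w)/H_w^2$. Take $s=s_v/H_v$ and $u=\kappa2^k$ with $\kappa=\eps^2/(1600K^2\Lambda^3)$. On $G_v$, apart from a set of $\IP^w$-measure $e^{-u}$, we find
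\begin{align*}
 \sqrt{L(x_w)}\leq(1-\delta)s_v+20K\Lambda^{3/2}a\sqrt u=(1-\delta)s_v+\tfrac12\eps\gamma_v=s_w.
\end{align*}
Thus, $\IP^w(G_v)\leq p_w+e^{-\kappa2^k}$. Inserting this and \eqref{Eq: cost bound} into Proposition~\ref{Prop: key} gives
\begin{align}
\label{Eq: recursion}
 p_v\leq\max_wp_w+3N_k^{-1/4}+e^{-\kappa2^k}.
\end{align}

\smallskip

\emph{Step 4: Terminal nodes and conclusion.}

\smallskip

\noindent At a terminal node we apply Corollary~\ref{Cor: one level} to the schedule of $v$ and the functions $1-\psi_w$. By \eqref{Eq: child energy} and Lemma~\ref{Lem: tree}(3),
\begin{align*}
 \theta\leq\frac{32\Lambda TH_v^2}{a_v^22^{k_v}\log2}\leq\frac{47\Lambda s_v^2}{\gamma_v^2}\leq\frac{47\Lambda\eps^2}{\delta_0^2}.
\end{align*}
We fix $\eps$ so small that this implies $p_v\leq\frac18$. Then we fix $k_0$ so large that the error terms in \eqref{Eq: recursion}, summed over $k\geq k_0$, are at most $\frac18$. The levels increase strictly along branches, so $p_v\leq\frac14$ at the root. There we also have $\IP_\pi(L(x_v)>16T)\leq\frac1{16}$, because $\IE_\pi L(x_v)=T$. This proves \eqref{Eq: claim}.

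\smallskip

\emph{Step 5: The upper bound.}

\smallskip

\noindent Start the walk at any point and let $h_t=P_th_{t-1}$ be the density of $X_t$ with respect to $\pi$. As in \cite{SZ,SS}, we first bound its $L^2$-norm. Put $y_j=\|h_{j\Lambda}\|^2-1$ and $M=4\Lambda^2\Delta^2$. We have $y_j\leq\max h_{j\Lambda}-\min h_{j\Lambda}$, so \eqref{Eq: dissipation} and \eqref{Eq: window} give
\begin{align*}
 y_j^2\leq\Delta^2\cE(h_{j\Lambda})\leq M(y_{j-1}-y_j).
\end{align*}
Also, $y_0\leq M$ by \eqref{Eq: R lower}. Distinguishing whether or not $y_j\geq y_{j-1}/2$, we see that $1/y_j-1/y_{j-1}\geq1/(2M)$ as long as $y_j>0$. Hence, $\|h_{T_0}\|^2\leq2$ for $T_0=\Lambda\lceil2M\rceil\leq9\Lambda^3\gamma^2$.

Now let $L$ denote the local time accumulated during the $T$ steps from time $T_0$ onwards. Put $\bar\eta=(1-\vartheta)/16$ and $u=\bar\eta^2T/(400\Lambda^3\gamma^2)$, and assume $u\geq4$. Take admissible partitions for which the maximum in the definition of $\gamma$ is at most $2\gamma$, and choose a representative in every member. The representatives of $A_0(x),A_1(x),\dots$ form a chain from a fixed point to $x$. In all chains together there are at most $N_{k+1}$ links between generations $k$ and $k+1$. To such a link with distinct ends $y,z$ we apply Lemma~\ref{Lem: concentration}(1) with $b_t=\one_{\{y\}}/\pi(y)$, $\rho=R(y,z)$, the exponent $u2^k$, and
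\begin{align*}
 \eta=10\,d(y,z)\sqrt{\Lambda^3u2^k/T}.
\end{align*}
These numbers sum to at most $\bar\eta$ along every chain. The lemma yields $L(y)+T\leq e^{2\eta}(L(z)+T)$ with failure probability at most $\sqrt2e^{-u2^k}$, and likewise with $y,z$ exchanged. So, with probability at least $1-Ce^{-u}$, all the numbers $L(x)+T$ are within a factor $e^{4\bar\eta}$ of each other. Since $\int L\dd\pi=T$, this implies
\begin{align*}
 \min_xL(x)\geq(2e^{-4\bar\eta}-1)T\geq\tfrac12(1+\vartheta)T,
\end{align*}
and hence $\bl\leq T_0+T$ provided that $T\geq2T_0/(1-\vartheta)$. Summing the resulting tail bound over $T$ completes the proof.
\end{proof}

\section{Arbitrary schedules}
\label{Sec: general}

\noindent In view of \eqref{Eq: DLP}, we may replace $\tcov(\overline P_T)$ by $\gamma(\overline P_T)^2$ in Theorem~\ref{Thm: General}. Throughout this section the reference matrix is $P=\overline P_T$, so that $\sum_{t\leq T}\cE_t=T\cE$. Concentration of the cost is no longer available, and we use its mean instead.

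\begin{proof}[Proof of Theorem~\ref{Thm: General}(1)]
The walk only uses edges of $\overline P_T$ up to time $T$, so this matrix is irreducible. Fix a universal $k_0\geq4$ with $\sum_{k\geq k_0}2N_k^{-1/4}\leq\frac14$ and take the tree from Lemma~\ref{Lem: tree}. By \eqref{Eq: tree value} and \eqref{Eq: diameter} it suffices to prove $\Gamma^2\leq CT\log_2\log_2n$, and we may assume $\Gamma>0$.

This time we put $\delta_v=\min\{1,\gamma_v/(\Gamma H_v)\}$ and call $v$ terminal if $\delta_v=1$. At other nodes $H_w=H_v-\gamma_v/\Gamma>0$, so every branch meets a terminal node. Whether or not $v$ is terminal, \eqref{Eq: child energy} and Lemma~\ref{Lem: tree}(3) show that $g_w=1-\delta_v\psi_w$ satisfies
\begin{align*}
 \sum_{t=1}^T\cE_t^v(g_w)\leq32T\delta_v^2H_v^2/a_v^2\leq32T\,2^{k_v}/\Gamma^2.
\end{align*}
Let $G=\{\cov\leq T\}$. Proposition~\ref{Prop: key} with $q=\frac12\log N_{k_v}$ and \eqref{Eq: mean cost} yield
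\begin{align*}
 \IP^v(G)\leq\max_w\IP^w(G)+2N_{k_v}^{-1/4}+740\,T/\Gamma^2.
\end{align*}
The maximum vanishes if $v$ is terminal, since then $g_w(x_w)=0$. A branch has at most $\log_2\log_2n$ interior nodes because $N_{k_v}\leq n$. Hence,
\begin{align*}
 \tfrac12<\IP_\pi(G)\leq\tfrac14+740\,T\,\Gamma^{-2}\log_2\log_2n.&\qedhere
\end{align*}
\end{proof}

For the example we work with finite schedules $P_1,\dots,P_T$, which can be continued by the identity. We record the failure probability $f=\IP_\pi(\cov>T)$ and, for $S\subseteq V$, the expected number $e(S)=\sum_{t\leq T}\cE_t(\one_S)$ of exits from $S$. The next lemma runs a given schedule inside each of $N$ copies, almost without fail and yet only about once per copy. Visits at independent random times would need about $\log N$ runs per copy.

\begin{lem}
\label{Lem: carousel}
Let a finite schedule on $(V',\pi')$ with data $f',e'$ be given. Let $0<\delta\leq\frac12$, let $N\geq16/\delta^2$ be an integer, and put $m=\lceil6\delta^{-1}\log N\rceil$. There is a finite schedule on a space consisting of $N$ copies of $V'$, all of equal mass, and $Nm+1$ further points, such that
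\begin{align*}
 f\leq Nf'+\frac{2^{11}}{\delta^4N}\qquad\text{and}\qquad e(S)\leq(1+4\delta)\big(e'(S)+m\pi'(S)\big)
\end{align*}
for every subset $S$ of a copy.
\end{lem}

\begin{proof}
The construction depends on a parameter $\eps>0$, which tends to $0$ while everything else is fixed.

\smallskip

\emph{Step 1: The schedule.}

\smallskip

\noindent The further points are a \emph{cart} and \emph{cells} indexed by $\IZ/Nm\IZ$. The cells $km+p$ with $0\leq p<m$ form the $k$-th \emph{block}, $0\leq k<N$, and $p$ is the position in the block. Let $\mu$ give mass $1$ to each cell, mass $(1-\delta)\eps$ to the cart, and let it equal $\eps\pi'$ on each copy. We normalize $\mu$ to obtain $\pi$.

Let $B$ be the cart or a copy. In a \emph{contact} of $B$ with a cell, each $x\in B$ jumps to the cell with probability $\frac12$, the cell jumps to $x\in B$ with probability $\frac12\mu(x)$, and there are no other jumps. This is a lazy reversible matrix. A \emph{sweep} consists of two parts.
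\begin{itemize}
 \item The cart makes $\lceil1/\eps\rceil$ consecutive contacts with each of the cells $0,1,\dots,Nm-1$, in this order.
 \item For each $k$ in turn, the $k$-th copy makes one contact with each cell of the $k$-th block, in decreasing order. It then runs the given schedule once, while all points outside this copy stay put.
\end{itemize}
Our schedule begins with contacts of the cart with all cells in cyclic order, repeated until a walk started outside the copies visits the cart and all cells with probability at least $1-\eps$. After that it performs $\lfloor t^*/\eps\rfloor$ sweeps, where $t^*=(1+4\delta)Nm$.

Let $B$ be a copy and $S\subseteq B$. One sweep contributes $\pi(B)(e'(S)+\frac m2\pi'(S))$ to $e(S)$, and the initial phase contributes nothing. As $\pi(B)\leq\eps/(Nm)$, the bound for $e(S)$ follows.

\smallskip

\emph{Step 2: The limit $\eps\to0$.}

\smallskip

\noindent By stationarity the walk is in a cell at time $0$, and again when the sweeps begin, with probability $1-O(\eps)$. Suppose it is in a cell with position $p$ at the start of a sweep. The repeated contacts with the cart equilibrate up to an error $2^{-1/\eps}$. Hence, with probability $(1-\delta)\eps+O(\eps^2)$ the cart takes the walk to the next cell. With probability $\eps/2+O(\eps^2)$ the walk enters the copy of its block, at a point with law $\pi'$. It leaves at the $G$-th subsequent contact of this copy, where $\IP(G=j)=2^{-j}$ for $j\geq1$, and arrives at position $p-G$ modulo $m$ of the same block. Anything else that changes its cell has probability $O(\eps^2)$.

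We call a trip through a copy a \emph{wrap} if $G>p$. Exactly in this case the walk is inside the copy during a run of the given schedule. At the start of the first such run its law is still $\pi'$, independently of $G$ and of the history before the trip. So, the first wrap in a block fails to cover the copy with conditional probability at most $f'$.

The trips last a number of sweeps with bounded mean. Therefore, if we measure time in units of $1/\eps$ sweeps, the sequence of trips and their times converges in law to that of the following chain on the cells. It steps forward at rate $1-\delta$, and at rate $\frac12$ it jumps backward by $G$, cyclically within its block. It remains to prove that this chain, from any starting cell, wraps in every block before time $t^*$ except with probability $1/N+2^{10}/(\delta^4N)$. We then take $\eps$ so small that all error terms add up to at most $1/N$.

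\smallskip

\emph{Step 3: The limiting chain.}

\smallskip

\noindent The chain can leave a block only by stepping forward from position $m-1$, so it visits the blocks in cyclic order and enters each at position $0$. Until it wraps or leaves, its position follows a walk $Y$ on $\IZ$ with jumps $+1$ at rate $1-\delta$ and $-G$ at rate $\frac12$. For $z=1+\delta/2$ we have
\begin{align*}
 (1-\delta)(z-1)+\tfrac12\big(\IE z^{-G}-1\big)=(z-1)\Big(1-\delta-\frac1{1+\delta}\Big)\leq0,
\end{align*}
so $z^Y$ is a supermartingale. Consequently, a sojourn that starts at position $0$ contains no wrap with probability at most $z^{-m}\leq e^{-\delta m/3}\leq N^{-2}$.

The position in the block is a random walk on $\IZ/m\IZ$ with uniform invariant measure. Blocks are thus left at the long-run rate $(1-\delta)/m$, and by the renewal theorem a sojourn starting at $0$ has mean length $m/(1-\delta)\leq(1+2\delta)m$. Next, $Y$ has drift $-\delta$. By optional stopping, the chain wraps or leaves after mean time at most $(m+2)/\delta$ from any position. After a wrap it lands at $m-1$ and leaves at its next jump with probability at least $\frac14$. So, from any position the remaining sojourn has mean at most $M=16m/\delta$, and by Kac's moment formula it has second moment at most $2M^2$.

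Consider the initial sojourn and the $N$ subsequent ones, which pass through all blocks. Their lengths are independent. As $M\leq\delta Nm$, their sum has mean at most $t^*-\delta Nm$, and its variance is at most $4NM^2$. By Chebyshev's inequality it is at least $t^*$ with probability at most $2^{10}/(\delta^4N)$. One of the $N$ full sojourns lacks a wrap with probability at most $1/N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm: General}(2)]
Let $J$ be large. Put $\delta=1/J$ and, for $1\leq j\leq J$,
\begin{align*}
 M_j=2^{4^{2J-j}},\qquad m_j=\lceil6J\log M_j\rceil\leq M_j.
\end{align*}
Let $V_0$ be a point with the empty schedule. Obtain $V_j$ from $V_{j-1}$ by Lemma~\ref{Lem: carousel} with $N=M_j$, and let $V=V_J$. Since $M_{j-1}=M_j^4$ and $M_j\geq2^{4^J}$, the failure probabilities satisfy $f_j\leq M_j^{-1/2}$ by induction. In particular, $\IP_\pi(\cov\leq T)>\frac12$, where $T$ is the length of the final schedule. From $|V_j|\leq3M_j^2|V_{j-1}|$ we get $\log\log n\leq4J$, and $n\geq2^{4^J}$.

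Let $B\subseteq V$ be any of the copies of $V_{j-1}$. In $V_j$ it has at most $(1+4\delta)m_j$ expected exits. For $i>j$ its mass in $V_{i-1}$ is at most $1/M_{i-1}\leq1/m_i$. Therefore, Lemma~\ref{Lem: carousel} gives
\begin{align*}
 e(B)\leq(1+4/J)^J(m_j+J)\leq CJ2^{k_j},\qquad k_j:=2(2J-j)-1.
\end{align*}
As $\cE(\one_B)=e(B)/T$, every point of $B$ has distance at least $c\,2^{-k_j/2}\sqrt{T/J}$ from every point outside $B$.

Finally, let $(\cA_k)$ be admissible. Since $|\cA_{k_j}|\leq\sqrt{M_j}<M_j$, every copy of $V_j$ includes a copy of $V_{j-1}$ that contains no member of $\cA_{k_j}$. Choosing such copies for $j=J,\dots,1$, each inside the previous one, we end with a point $x$ for which $2^{k_j/2}\diam A_{k_j}(x)\geq c\sqrt{T/J}$ for all $j$. Summing over $j$ shows $\gamma(\overline P_T)^2\geq cJT\geq\frac c4T\log\log n$.
\end{proof}

\section{Further remarks and open questions}

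\noindent Corollary~\ref{Cor: one level} loses no factor $\log\log n$, since it involves a single scale. For instance, the $n$ functions $1-\one_{\{x\}}$ give
\begin{align*}
 \IP_\pi(\cov\leq T)\leq18\Big(\frac T{2n\log n}\Big)^{1/3}
\end{align*}
for every schedule. This extends the order of Feige's lower bound \cite{Feige} to time-dependent walks.

The upper bound in Theorem~\ref{Thm: Main} uses only the second inequality in \eqref{Eq: Ass}. For the lower bound we needed both, and we do not know whether this is necessary. The first inequality alone excludes a gain of more than order $\log\log n$, by Theorem~\ref{Thm: General}(1). Our example does not decide the matter, because it concentrates the conductance of each edge in short bursts. It also relies on a very non-uniform measure $\pi$. We therefore leave the following open.

\begin{pb}
Does $\cE_t\leq\cE$ for all $t$ imply $\IE_\pi\cov\geq c\,\gamma(P)^2$? Is the factor $\log\log n$ in Theorem~\ref{Thm: General} still attained when $\pi$ is uniform?
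\end{pb}

\end{document}
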